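# Maximum Flow from Few Matrix Products, and Applications

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that an exact minimum $s$-$t$ cut of a dense directed graph can be found without reading most of the graph, provided that one can multiply by its adjacency matrix. For $n$ vertices and polynomially bounded integer capacities, our randomized algorithm uses $n^{3/4+o(1)}$ matrix-vector products, made in $n^{1/4+o(1)}$ rounds, and $n^{7/4+o(1)}$ further steps. Different flow problems on one graph can share these products. With current bounds on matrix multiplication, any $k\le\sqrt n$ maximum flow values can be computed in $k^{3/4}n^{2+o(1)}$ steps, the values from one source to all sinks in $n^{17/6+o(1)}$ steps, and the values for all pairs in $n^{3.8+o(1)}$ steps. A single minimum cut with translation invariant capacities takes $n^{7/4+o(1)}$ steps. The same bounds apply to edge and vertex connectivities and to ranks of generic matrices.

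## 1 Introduction

Given a directed graph with $n$ vertices, $m$ arcs and integer capacities, the maximum flow value from $s$ to $t$ equals the smallest capacity of a cut separating $s$ from $t$. Several special cases are matrix ranks. The size of a maximum bipartite matching is the rank of a generic matrix, and edge connectivities are ranks of submatrices of a network coding matrix [11]. Cheung, Kwok and Lau [10] showed how to compress a matrix before computing its rank, and derived faster algorithms for matchings and for maintaining all pairs edge connectivities.

One maximum flow can now be computed in $m^{1+o(1)}$ steps [9], which is about the time to read the graph. We ask whether the cost per problem can be polynomially smaller than this, when many problems share a graph or when the graph has a short description. For the all pairs problem there are three main approaches in the literature.

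1. One can solve each pair separately, in $n^2m^{1+o(1)}$ steps. For sparse graphs this is optimal under the strong exponential time hypothesis [13].

2. For unit capacities one can compute ranks. This takes $\tilde O(m^\omega)$ steps [11], or $\tilde O((dn)^\omega)$ steps if only values up to $d$ are wanted [3], where $\omega$ is the matrix multiplication exponent.

3. For undirected graphs with edge capacities one can build a Gomory-Hu tree in $m^{1+o(1)}$ steps [2]. Directed graphs have no such tree.

On dense directed graphs these approaches need $n^{4+o(1)}$ steps, and a polynomial improvement without fast matrix multiplication would contradict the combinatorial 4-clique conjecture [1]. The closest work is by Trabelsi [21, 22]. He uses matrix multiplication to *verify* all the values in subquartic time, and asks whether they can be computed in such time.

### 1.1 Main Results

Let $V$ be a set of $n$ vertices and let $s,t$ be two additional vertices. All capacities in this paper are nonnegative integers bounded by $n^{O(1)}$. Write the capacities inside $V$ in binary, as $c(v,u)=\sum_i 2^iA_i(v,u)$ with 0-1 matrices $A_i$. The capacities $c(s,v)$ and $c(v,t)$ are given explicitly.

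Reading an entry of $A_i$ takes one step. A *multiplication* returns $A_iX$ or $A_i^TX$ for a chosen $n\times\lceil\sqrt n\rceil$ matrix $X$ of integers with polylogarithmically many bits.

**Theorem 1.1.** *For any $1\le R\le n^{1/4}$, there is a randomized algorithm that finds a minimum $s$-$t$ cut and its value with high probability, using $R\,n^{o(1)}$ multiplications and $n^{2+o(1)}/R$ further steps.*

The algorithm does not output a flow, which may have $\Omega(n^2)$ nonzero entries.

The matrices $A_i$ never change, so many runs can be served by one matrix product. Let $\omega(a,b,c)$ be the exponent of the product of an $n^a\times n^b$ and an $n^b\times n^c$ matrix.

**Theorem 1.2.** *Fix $\kappa>0$. Given $k=n^\kappa$ minimum cut problems that differ only in the capacities $c(s,v)$ and $c(v,t)$, all of them can be solved with high probability in*

$$n^{1+(\kappa+\omega(1,1,\kappa+1/2))/2+o(1)}$$

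*steps. With the bounds of [23], this is at most $k^{3/4}n^{2+o(1)}$ for $\kappa\le1/2$, and at most $k\cdot n^{7/4+1/(8\kappa+4)+o(1)}$ for $\kappa\ge 1/2$.*

Thus the cost per problem is truly subquadratic already for $n^{0.001}$ problems.

### 1.2 Applications

The first application is to flows and connectivities between many pairs.

**Theorem 1.3.** *In a directed graph with arc capacities, vertex capacities or both, one can compute with high probability the maximum flow values and minimum cuts*

1. *for any $k\le\sqrt n$ pairs in $k^{3/4}n^{2+o(1)}$ steps,*
2. *from one source to all sinks in $n^{17/6+o(1)}$ steps,*
3. *for all pairs in $n^{3.8+o(1)}$ steps.*

| | $\sqrt n$ pairs | one source | all pairs |
|---|---|---|---|
| separate flows [9] | 2.5 | 3 | 4 |
| this paper, with the laser method [4, 24] | 2.436 | 2.898 | 3.861 |
| this paper, with [17, 23] | 2.375 | 2.834 | 3.8 |

Table 1.1: Exponents of $n$ for dense directed graphs

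The second application is to a single instance with structure.

**Theorem 1.4.** *If $V$ is a box in $\mathbb Z^d$ for a fixed $d$, and $c(v,u)$ depends only on $u-v$, then a minimum $s$-$t$ cut can be found with high probability in $n^{7/4+o(1)}$ steps, for arbitrary $c(s,v)$ and $c(v,t)$.*

The third is to matrix rank. A matrix is *generic* if its nonzero entries are distinct indeterminates.

**Theorem 1.5.** *The ranks of any $n^\kappa$ submatrices of a generic $n\times n$ matrix can be computed with high probability in the time of Theorem 1.2. If the pattern of nonzeros is Toeplitz, the rank of any one submatrix takes $n^{7/4+o(1)}$ steps.*

### 1.3 Methods

We place the vertices on the real line and follow the minimizer of a smoothed cut function as $s$ and $t$ are pulled apart. Each vertex chooses its own smoothing radii, so that its edges have total weight about $n$ at every length scale. This plays the role of the weighted barrier of Lee and Sidford [14], but the weights come from one-dimensional equations. Increasing the distance from $s$ to $t$ by a factor $1+1/R$ raises the optimality gap by only about $n^2/R^2$. It therefore suffices to reduce a gap in time proportional to that gap.

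As in [10], we compress first and then work on a small object. A few multiplications reduce the graph to about $n^{3/2}$ explicit edges and bundles of edges. A bundle stands for edges with a common head whose tails tend to move together. We find such tails by comparing the distributions of short random walks.

We minimize the compressed function with the dynamic data structure of van den Brand et al. [8]. Penalty terms detect when part of the compression is about to become inaccurate. We then read the edges concerned and delete the penalty, and the resulting drop in the function pays for the reading.

## 2 Fast Minimum Cut Algorithm

In this section we prove Theorem 1.1, assuming a descent step that is developed in Sections 3 and 4.

We first make the problem undirected by a classical reduction [18]. For each nonzero $A_i(v,u)$ take an *arc* of class $i$ and capacity $2^i$, with tail $v$ and head $u$. Let $\mathrm{in}(v)$ and $\mathrm{out}(v)$ be the total capacities entering and leaving $v$ inside $V$. They are found with $O(\log n)$ multiplications. In two further classes, take arcs $(v,s)$ of capacity $2c(s,v)+\mathrm{in}(v)+1$ and arcs $(v,t)$ of capacity $2c(v,t)+\mathrm{out}(v)+1$.

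For $y\in\mathbb R^{V\cup\{s,t\}}$, let $F(y)$ be the sum over all arcs $(v,u)$ of the capacity times $|y_v-y_u|$. If $y$ is the indicator of the source side of a cut, then $F(y)$ is twice the directed cut value plus the constant $n+\sum_v\mathrm{in}(v)$. So we minimize $F$ over such indicators.

Let $C$ be the total capacity of the arcs, let $C_0$ be a large constant, and let $Z=2^{O(\sqrt{\log n})}$ be the number in Lemma 3.6. Set

$$Y=n^4C,\quad J=\lceil3\log_2Y\rceil,\quad L=\lceil C_0\log Y\rceil,\quad \epsilon=L^{-30},\quad \Lambda=Z/\epsilon^7,\quad W=n\Lambda .$$

We assume $n$ is large. A quantity is *negligible* if it is at most $e^{-L}Y^{O(1)}$, with the exponent of $Y$ independent of $C_0$. Real numbers are computed to within $e^{-L^2}$, using polylogarithmically many bits. Comparing such approximations instead of exact values affects only constants below.

Replace each arc by $J$ parallel *edges*, the $j$-th having $2^{-j}$ times its capacity. A *row* is the set of all edges with a given tail, class and index $j$. We ignore empty rows, and there are $O(nL^2)$ others. For an edge $e=(v,u)$, let $c_e$ be its capacity and let $z_e=y_v-y_u$. Let

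$$f(\zeta)=\ln(2\cosh\zeta),\qquad E(\zeta)=f(\zeta)-\zeta f'(\zeta).$$

Then $f'=\tanh$ and $f''(\zeta)=\Theta(e^{-2|\zeta|})$. The function $E$ decreases in $|\zeta|$, is at most $\ln 2$, and is $\Theta((1+|\zeta|)e^{-2|\zeta|})$. Give each row $r$ a variable $\lambda_r$ and a *radius* $\rho_r=Y^5e^{-\lambda_r}$, and define

$$P(y,\lambda)=\sum_r\Big(\frac W2\lambda_r^2+\sum_{e\in r}c_e\rho_rf(z_e/\rho_r)\Big),\qquad \Phi(y)=\min_\lambda P(y,\lambda).$$

The function $\rho f(z/\rho)$ is convex in $(z,\rho)$, and its derivative in $\rho$ is $E(z/\rho)>0$. Hence $P-\frac W2\|\lambda\|^2$ is convex, and so is $\Phi$. The minimizer $\lambda(y)$ is determined by

$$\sum_{e\in r}c_e\rho_rE(z_e/\rho_r)=W\lambda_r. \tag{2.1}$$

Using $f(\zeta)\ge|\zeta|$ for the lower bound and $\rho_r=1/Y$ for the upper bound, we have

$$(1-2^{-J})F(y)\le\Phi(y)\le F(y)+n^{2+o(1)}. \tag{2.2}$$

We always keep $y_t=0$. Let $\Phi^*(\beta)$ be the minimum of $\Phi$ subject to $y_s=\beta$, and let $\mathrm{gap}(y)=\Phi(y)-\Phi^*(y_s)$. Call $y$ *bounded* if $0\le y_s\le2n^3$ and $\mathrm{gap}(y)\le n^3$. Every vertex has an arc to $t$, so (2.2) gives $\|y\|_\infty\le Y$ for bounded $y$.

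**Lemma 2.1.** *Let $y$ be bounded and $\lambda=\lambda(y)$. Then $1\le\lambda_r\le L$ and $\rho_r\ge1/Y$. The radii $\rho_1,\dots,\rho_J$ of the rows with a given tail and class satisfy $\rho_j\le\rho_{j+1}\le2\rho_j$ and $\rho_J\ge2Y$.*

*Proof.* The left side of (2.1) increases with $\rho_r$ and the right side decreases. The left side is below $1$ at $\rho_r=1/Y$ and above $W$ at $\rho_r=Y^5/e$. This gives the first claims. Passing from $j$ to $j+1$ halves the left side, and doubling the radius at least doubles it. For $j=J$ it is still below $1$ at radius $2Y$. □

The next lemma lets us move $s$ at a cost quadratic in the distance moved.

**Lemma 2.2.** *If $y$ is bounded and $0<\delta\le1/2$, then $\mathrm{gap}((1+\delta)y)\le2\,\mathrm{gap}(y)+\delta^2n^{2+o(1)}$.*

*Proof.* Multiply $y$ and all radii by $1\pm\delta$. This multiplies the edge terms of $P$ by $1\pm\delta$ and subtracts $\ln(1\pm\delta)$ from each $\lambda_r$. Adding the two cases gives

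$$\Phi((1+\delta)y)+\Phi((1-\delta)y)\le2\Phi(y)+O(\delta^2WnL^3).$$

With $\beta=y_s$, convexity of $\Phi^*$ gives $\Phi((1-\delta)y)\ge\Phi^*((1-\delta)\beta)\ge2\Phi^*(\beta)-\Phi^*((1+\delta)\beta)$. Combine the two inequalities. □

To reduce the gap, it is enough to work with fixed radii. Given $y$, let $\Psi(y')=P(y',\lambda(y))$, and let $\Gamma=\Psi(y)-\min\{\Psi(y'):y'_s=y_s\}$. Note that $\Phi\le\Psi$, with equality at $y$.

**Lemma 2.3.** *If $y$ is bounded, then $\Omega(\mathrm{gap}(y)/L^2)\le\Gamma\le\mathrm{gap}(y)$.*

*Proof.* The upper bound is clear. Let $U(\lambda')=\min\{P(y',\lambda'):y'_s=y_s\}$, which is $W$-strongly convex. Let $\lambda=\lambda(y)$ and let $\lambda+h$ minimize $U$. By Lemma 2.1, $\|h\|_\infty\le L$.

Writing $\zeta_e=z_e/\rho_r$, we have

$$\partial^2P/\partial\lambda_r^2=W+\sum_{e\in r}c_e\rho_r\big(E(\zeta_e)+\zeta_e^2f''(\zeta_e)\big).$$

Suppose $\lambda_r$ changes by at most $1/L$. The terms with $|\zeta_e|>L$ remain negligible. Every other term remains $O(L)$ times the corresponding term of (2.1). So the second derivative remains $O(WL^2)$.

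Let $\theta$ be a small constant times $L^{-2}$. As $\lambda$ minimizes $P(y,\cdot)$, we get

$$U(\lambda-\theta h)\le P(y,\lambda-\theta h)\le\Phi(y)+\tfrac W2\theta\|h\|^2.$$

By strong convexity,

$$U(\lambda)\le\frac{U(\lambda-\theta h)+\theta U(\lambda+h)}{1+\theta}-\frac W2\theta\|h\|^2\le\Phi(y)-\frac\theta{1+\theta}\mathrm{gap}(y).$$

This proves the lower bound. □

**Theorem 2.4.** *Given a bounded $y$, one can find with high probability a vector $y'$ with $y'_s=y_s$ and*

$$\Psi(y')\le\Psi(y)-\epsilon^2\Gamma/2+n^{3/2+o(1)},$$

*using $n^{o(1)}$ multiplications and $(\Gamma+n^{3/2})n^{o(1)}$ expected further steps.*

*Proof of Theorem 1.1.* Let $K=n^{2+o(1)}/R^2$. Since $R\le n^{1/4}$, we can choose the $o(1)$ term so that, by Lemma 2.3, polylogarithmically many applications of Theorem 2.4 reduce a gap of at most $3K$ to at most $K$. Choose $\delta=n^{-o(1)}/R$ so that the last term in Lemma 2.2 is at most $K$.

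Start with $y_s=1/Y$ and all other coordinates zero. The gap is at most $1$, because $\Phi$ is even and convex, and $\Phi(y)\le\Phi(0)+C/Y$. Repeatedly multiply $y$ by $1+\delta$ and reduce the gap to $K$, until $y_s\ge n^3$. There are $Rn^{o(1)}$ repetitions, each taking $n^{o(1)}$ multiplications and $Kn^{o(1)}$ steps.

Let $F^*$ be the minimum of $F$ over cuts. By (2.2), the final vector has $F(y)/y_s\le F^*+o(1)$. Cutting at a uniformly random threshold in $(0,y_s)$ gives expected value at most $F(y)/y_s$. Cut values are integers, so this cut is minimum with probability $1-o(1)$. Its value takes $O(\log n)$ multiplications to compute. Finally, stop any run that exceeds ten times the time bound, make $O(\log n)$ runs, and return the best cut. □

## 3 Compression Algorithm

In this section we fix a bounded $y$ and $\lambda=\lambda(y)$, and build a description of the graph of size $n^{3/2+o(1)}$. For an interval $I$, let $n(I)$ be the number of $u\in V$ with $y_u\in I$.

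Consider a row with tail $v$, edge capacity $c$ and radius $\rho$. Let $\ell_0$ be the power of two in $(\rho/2,\rho]$. A dyadic interval of length $\ell$ is *admissible* if $\ell=\ell_0$, or if $\ell>\ell_0$ and its distance from $y_v$ is at least $L\ell$. The maximal admissible intervals partition the line. The parent of a maximal interval is not admissible, so all points of a maximal interval of length $\ell$ are within $3L\ell$ of $y_v$.

A *piece* consists of the row and one maximal interval $I$ meeting $[-Y,Y]$. Its edges are the edges of the row with head in $I$, and its *length* $\ell$ is the length of $I$. A row has $O(L)$ pieces of each length, and $O(L^2)$ in all. A piece is *near* if $\ell=\ell_0$, and *far* otherwise. For a near piece let $\varphi$ be the largest power of two that is at most $c\inf_{x\in I}e^{-2|y_v-x|/\rho}$. For a far piece let $\varphi=0$.

Two pieces are in the same *block* if they have the same class, index $j$, interval $I$ and value $\varphi$, and their tails lie in the same dyadic interval of length $\ell$. Edges to $s$ and $t$ are given explicitly and belong to no block. Each interval occurs in $O(L^4)$ blocks, so

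$$\sum_{\text{blocks}}n(I)=\tilde O(n). \tag{3.1}$$

For a displacement $\Delta$ with $\Delta_s=\Delta_t=0$ and an edge $e=(v,u)$, write $x_e=\Delta_v-\Delta_u$. With $g=\nabla\Psi(y)$,

$$\Psi(y+\Delta)-\Psi(y)=g\cdot\Delta+\sum_eD_e(x_e), \tag{3.2}$$

where

$$D_e(x)=c\rho\big(f((z_e+x)/\rho)-f(z_e/\rho)\big)-cx\tanh(z_e/\rho)\ge0.$$

The derivative of $D_e$ lies between $-\sigma_e^-$ and $\sigma_e^+$, where $\sigma_e^\pm=c(1\mp\tanh(z_e/\rho))\ge\varphi$.

In far pieces $|z_e|\ge L\ell>L\rho$, and we round $\tanh$ to $\pm1$. From now on, inequalities about a single edge hold up to a negligible multiple of $1+|x|$. Let $H(x)=\min\{x^2,|x|\}$. We will use $H(ax)\le aH(x)$ for $0\le a\le1$, $H(ax)\le a^2H(x)$ for $a\ge1$, and $H(x_1+\dots+x_k)\le k^2\sum_iH(x_i)$.

**Lemma 3.1.** *Let $e$ be an edge of a piece with parameters $\ell$ and $\varphi$.*

1. *$D_e(x)=\Omega(\varphi\ell H(x/\ell))$ for all $x$, and $D_e(x)=O(\varphi x^2/\ell)$ for $|x|\le\ell$.*
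2. *$D_e(x)\ge\sigma_e^\pm(\pm x-7L\ell)^+$.*
3. *Within a block, the numbers $\sigma_e^+$ agree up to a constant factor, and so do the numbers $\sigma_e^-$.*

*Proof.* In a near piece, $D_e''=\Theta(\varphi/\ell)$ on $[-\ell,\ell]$. In a far piece, $D_e$ is negligible there. Together with convexity, this gives the first claim.

For the second claim, take the plus sign by symmetry and let $\zeta=z_e/\rho$. Since $f(a)\ge a$ for all $a$, we have $D_e(x)\ge\sigma_e^+x-c\rho(f(\zeta)-\zeta)$. If $\zeta\ge0$, then $c(f(\zeta)-\zeta)\le ce^{-2\zeta}\le\sigma_e^+$. If $\zeta<0$, then $f(\zeta)-\zeta\le2|\zeta|+1$ and $c\le\sigma_e^+$. In both cases the subtracted term is at most $\sigma_e^+(2|z_e|+\rho)\le7L\ell\sigma_e^+$.

For the third claim, the larger of $\sigma_e^\pm$ is $\Theta(c)$ and the smaller is $\Theta(\varphi)$. If the tails lie outside $I$, then the sign of $z_e$ is constant in the block. Otherwise $\varphi=\Theta(c)$. □

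We need two routines. The first uses buckets as in dominance counting [16], and the second finds witnesses as in [20].

**Lemma 3.2.** *The vectors $\lambda$ and $g$ can be computed with $\tilde O(1)$ multiplications and $\tilde O(n^{3/2})$ steps.*

*Proof.* Sort $V$ by $y$ and divide it into $O(\sqrt n)$ buckets of at most $\sqrt n$ consecutive vertices. For each bucket and each power $d=O(L^2)$, multiply $A_i$ by the vector equal to $y_u^d$ on the bucket and zero elsewhere. Now for any $v$, interval $I$ and polynomial $\pi$ of degree $O(L^2)$, we can evaluate $\sum_{y_u\in I}A_i(v,u)\pi(y_u)$ in $\tilde O(\sqrt n)$ steps. Only the two buckets partly covered by $I$ are read directly.

The functions $f'$ and $E$ are analytic and $O(1+|\zeta|)$ on the strip $|\mathrm{Im}\,\zeta|\le1$. So on unit intervals they are approximated to our precision by Taylor polynomials of degree $O(L^2)$. Outside a range of length $O(L^2)$ they are constant to this precision. We can therefore evaluate the left side of (2.1) for any radius, find $\lambda_r$ by bisection, and sum the contributions to $g$ at the tails.

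For the contributions at the heads, fix a bucket and a power $d$. For every tail, add up the coefficients of $y_u^d$ over its pieces that cover the whole bucket, and multiply the resulting vector by $A_i^T$. Partly covered buckets are again read directly. □

**Lemma 3.3.** *Suppose an explicit list of edges is deleted from a block, and let $d\ge1$. By multiplying $A_i$ with $\tilde O(d)$ vectors, one can find with high probability the remaining edges of every piece that has at most $d$ of them. The further work is $\tilde O(nd)$, plus $\tilde O(1)$ per deleted edge.*

*Proof.* Hash the vertices in $I$ into $2\lceil d\rceil$ parts. For each tail and part, compute the number of neighbors and the sum of their indices, and subtract the deleted edges. A count of one reveals an edge. Each wanted edge is revealed with probability at least $1/2$, so $L$ repetitions suffice. □

Once we find an edge, all $J$ edges of its arc are *known*. Blocks with $n(I)\le\sqrt n$ are read directly. By (3.1) there are only $\tilde O(\sqrt n)$ other blocks. Call a block *firm* if $\varphi\ell\ge\Lambda/L^3$, and let $T=L^6$. We apply the algorithm in Figure 3.1 separately to every firm block with $n(I)>\sqrt n$.

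> **Input:** The bipartite graph $G$ formed by all edges of a block. Its left nodes are the pieces, and its right nodes are the vertices in $I$.
>
> **Algorithm:** Repeat $L$ times.
>
> 1. List the edges of all left nodes of degree at most $n(I)/\sqrt n$. Delete these nodes, and then all isolated nodes.
> 2. Choose $\nu\in\{0,\dots,T-1\}$ uniformly. The *walk of a node $x$* is the simple random walk in $G$ from $x$, with $\nu+1$ steps for a left node and $\nu$ steps for a right node. Let $\pi_x$ be the distribution of its end.
> 3. For $i=1,\dots,L$, choose a vector $\chi_i$ of independent standard Cauchy variables and a uniform $\theta_i\in[0,1)$. Two nodes are in the same cluster if they agree on all the numbers $\lfloor10\,\pi_x\cdot\chi_i+\theta_i\rfloor$.
> 4. A cluster with at least $\sqrt n$ right nodes is a *hub*. *Attach* its left nodes to it and delete them. In every other cluster, read all entries between its left and right nodes, and delete the edges found.

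Figure 3.1: Finding hubs.

For an attached piece $p$, its *home graph* is the graph $G$ at step 2 of the iteration that attaches it, and its walk is the walk defined there. Let $d(p)$ be its degree in the home graph, and let $\mu(p)=d(p)\varphi\ell$. Step 3 is the hashing scheme of [12], and the entropy argument below is a standard one for random walks (see [6]).

**Lemma 3.4.** *With high probability, no edge remains at the end, and nodes in one cluster have distributions $\pi_x$ within total variation distance $1/10$. Over all blocks there are $\tilde O(\sqrt n)$ hubs, and the algorithm takes $\tilde O(1)$ multiplications and $\tilde O(n^{3/2})$ steps.*

*Proof.* If $\|\pi_x-\pi_{x'}\|_1=\delta$, then $(\pi_x-\pi_{x'})\cdot\chi_i$ is $\delta$ times a standard Cauchy variable. If $\delta\ge1/5$, each $i$ separates $x$ from $x'$ with probability at least $1/2$. This proves the claim about clusters. In general, each $i$ separates them with probability $O(\sqrt\delta)$, since a Cauchy variable has a finite moment of order $1/2$.

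Let $X_0,X_1,\dots$ be the stationary walk on $G$, and let $h_\nu\in[0,\ln 2n]$ be the entropy of $X_\nu$ given $X_0$. By stationarity and the Markov property, $h_{\nu+1}-h_\nu$ is the mutual information of $X_{\nu+1}$ and $X_1$ given $X_0$. This is the expected Kullback-Leibler divergence of the $\nu$-step distribution of $X_1$ from the $(\nu+1)$-step distribution of $X_0$.

The differences telescope, and $X_0$ is a left node with probability $1/2$. So for a random $\nu$ and a random edge, the expected divergence between the distributions at its two ends is $O(L/T)$. By Pinsker's and Jensen's inequalities, the ends are in different clusters with probability $O(L(L/T)^{1/4})\le1/2$. Step 4 removes all edges inside clusters. Hence the expected number of edges remaining at the end is at most $n^22^{-L}$.

An iteration creates at most $n(I)/\sqrt n$ hubs, and its first step uses $\tilde O(n(I)/\sqrt n)$ vectors by Lemma 3.3. The numbers $\pi_x\cdot\chi_i$ are obtained by applying the transition matrix of $G$ at most $T$ times. Each application uses $A_i$ and $A_i^T$, with the deleted edges subtracted explicitly. Step 4 reads fewer than $\sqrt n$ entries per piece. We process all blocks in parallel and use (3.1). □

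After this, call a piece $p$ *dense* if the number $m_p$ of its unknown edges exceeds $n(I)/\sqrt n$. Its *weight* is

$$w_p=\Lambda n(I)+m_p\varphi\ell .$$

The first term will pay for reading the piece. The next lemma, which is the reason for choosing the radii by (2.1), says that the tail of $p$ is tied to some hub by a comparable weight.

**Lemma 3.5.** *For every dense piece $p$ of length $\ell$, there is an attached piece $\hat p$ with the same tail and class, of length at most $6L\ell$, such that $\mu(\hat p)=\Omega(w_p/L^3)$.*

*Proof.* A piece of a firm block that still has unknown edges is attached, and all its unknown edges are in its home graph. If $m_p\varphi\ell\ge\Lambda n(I)$, then $\varphi\ell\ge\Lambda$ and we take $\hat p=p$. So assume $w_p\le2\Lambda n(I)\le2W$.

Starting from the row of $p$, increase $j$ until the radius $\rho'$ is at least $\min\{2Y,3L\ell\}$. By Lemma 2.1 this is possible, and $\rho'\le6L\ell$. Let $c'$ be the edge capacity of this row and $\ell'$ the length of its near pieces. All edges of $p$ have $|z_e|\le\rho'$. Also $\ell'\ge\ell$: if $p$ is near, this holds because radii increase with $j$, and if $p$ is far, because $L\ell\le|z_e|\le\rho'$.

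Suppose $c'\rho'\ge W/(L^3\sqrt n)$. The interval $I$ is contained in the interval of a near piece $\hat p$ of the new row, with $\varphi'\ell'=\Omega(c'\rho')$. Its block is firm, and it has at least $m_p$ unknown edges. Hence $\mu(\hat p)=\Omega(m_pW/(L^3\sqrt n))=\Omega(\Lambda n(I)/L^3)$.

Suppose instead $c'\rho'<W/(L^3\sqrt n)$. The sum (2.1) for the new row is at least $W$, and far pieces contribute negligibly. So some near piece $\hat p$ contributes $\Omega(W/L)$. Let $m'\le n$ be its number of edges. Each edge contributes at most $c'\rho'$, and also at most $O(L\varphi'\ell')$. Thus $m'=\Omega(L^2\sqrt n)$ and $m'\varphi'\ell'=\Omega(W/L^2)$, so its block is firm. The piece loses at most $L\sqrt n$ edges to small clusters. It is therefore attached with $d(\hat p)\ge m'/2$, and $\mu(\hat p)=\Omega(W/L^2)$. □

Among the attached pieces with this tail, class and length bound, we choose one with the largest $\mu$ and call it the *anchor* of $p$. Its hub is the *hub of $p$*. An anchor serves $O(L^3)$ dense pieces.

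We now list the edges of all pieces that are not dense, using Lemma 3.3 and (3.1). The numbers $m_p$ and $w_p$ are not updated. Each tail has $\tilde O(\sqrt n)$ known edges, and every unknown edge lies in a dense piece.

A *group* is the set of dense pieces with a given block and hub. The pieces attached to one hub have a common length $\ell'$, and their tails lie in one interval of that length. The dense pieces they serve have length at least $\ell'/(6L)$, and so they fall into polylogarithmically many blocks. Hence there are $\tilde O(\sqrt n)$ groups.

A *bundle* $B$ is specified by a subset $X_B$ of a group and a head $u$. It consists of all unknown edges from $X_B$ to $u$, and $N_B\ge1$ denotes their number. Reading a bundle takes $|X_B|$ steps. The last lemma spreads this cost evenly over the pieces, by separating heavy rows and columns as is done in triangle listing [7].

**Lemma 3.6.** *There is $Z=2^{O(\sqrt{\log n})}$ such that the unknown edges can be partitioned into $n^{3/2+o(1)}$ bundles with*

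$$\sum_{B\text{ containing an edge of }p}|X_B|/N_B\le Z\,n(I) \tag{3.3}$$

*for every dense piece $p$ with interval $I$. The bundles and the numbers $N_B$ and $\sum_{e\in B}\sigma_e^\pm$ can be computed with $n^{o(1)}$ multiplications and $n^{3/2+o(1)}$ steps.*

*Proof.* Let $b=2^{\sqrt{\log n}}$. We process a set $X$ of pieces and a set $U$ of heads recursively, starting from a group and the vertices in its interval. Let $N(u)$ be the number of unknown edges from $X$ to $u$. Discard heads with $N(u)=0$, and stop if none is left. The *load* of a piece is the sum of $1/N(u)$ over its unknown edges into $U$. The loads add up to at most $n(I)$.

Let $X'$ be the set of pieces with load above $b\,n(I)/|X|$, so $|X'|<|X|/b$. Let $U'$ be the set of heads with fewer than $N(u)/b$ unknown edges from $X\setminus X'$. Output the bundle $(X\setminus X',u)$ for each $u\in U\setminus U'$, and recurse on $(X',U)$ and $(X\setminus X',U')$.

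Each recursive call divides $|X|$ or $\max_uN(u)$ by at least $b$ and increases neither. So there are $2^{O(\sqrt{\log n})}$ calls per group. Each call adds at most $b^2n(I)$ to the sum (3.3).

The counts and loads are products with $A_i^T$ and $A_i$, with the known edges subtracted. So are the sums of $\sigma_e^\pm$, after expanding them as polynomials in $y_u$ as in Lemma 3.2. Each call needs $\tilde O(1)$ vectors, and the groups are processed in parallel. □

## 4 Dynamic Minimization Algorithm

In this section we prove Theorem 2.4. We first describe a procedure for minimizing a piecewise linear function that changes over time, and then apply it to a compressed version of (3.2). We use the following data structure, with $n$ bounding the size of its graph up to a polynomial.

**Theorem 4.1** ([8], Definition 5.2 and Theorem 5.4). *There is a deterministic data structure, with a parameter $\alpha=n^{o(1)}$, for an undirected graph with positive edge weights $u_e$ of polynomially bounded ratio, a vertex vector $\bar g$ with sum zero, and a vertex vector $\Delta$. It supports inserting and deleting edges, moving an amount of $\bar g$ between two vertices, and reading an entry of $\Delta$. After each update it returns numbers $\hat g\le0$ and $\hat u$ for an implicit vertex set $S$, such that $\bar g(S)=\hat g$, the cut of $S$ has weight at most $\hat u$, and*

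$$\frac{\hat g}{\hat u}\le\frac1\alpha\min_z\frac{\bar g\cdot z}{\sum_{e=ab}u_e|z_a-z_b|}.$$

*On request it adds a given number in $(0,1/\hat u]$ to $\Delta$ on $S$. It then reports a set containing every edge $e=ab$ for which $u_e(\Delta_a-\Delta_b)$ has changed by at least a preset $\delta$ since it was inserted or last reported. In amortized terms, operations take $n^{o(1)}$ steps, and each request reports $n^{o(1)}/\delta$ edges.*

A *hinge* is a function $\xi^+$ with $\xi=w(x-\theta)$, where $x$ is a difference of two variables, $w>0$ is the *slope* and $\theta$ is the *threshold*. Some hinges with $w\theta\ge1$ are marked as *alarms*. The next lemma follows the dual interior point method of [8] (see also [15]).

**Lemma 4.2.** *Let $M$ be a linear function of differences plus $N$ hinges $\xi_i^+$, where hinges may be inserted and deleted. Let $\tilde M=M-\frac12\sum_i\ln(1+|\xi_i|)$. As long as the slopes, their inverses and the $|\xi_i|$ are $n^{O(1)}$, a deterministic procedure moves the variables $\Delta$, in amortized $n^{o(1)}$ steps per move or update, with the following properties.*

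1. *Each move decreases $\tilde M$ by at least $n^{-o(1)}$.*
2. *It may declare that an alarm* rings, *but only when $x\ge2\theta$. If ringing alarms are always deleted before the next move, then no move takes an alarm beyond $x=3\theta$.*
3. *When it has no move, $M(\Delta)\le\min M+N$.*

*Proof.* Let $\psi(\xi)=\xi^+-\frac12\ln(1+|\xi|)$, so $\psi''(\xi)=1/(2(1+|\xi|)^2)$. Let $\delta=1/(16\alpha)$. For each hinge keep the value $\bar\xi_i$ of $\xi_i$ at its last refresh, and write $r_i=1+|\bar\xi_i|$. In Theorem 4.1, represent the hinge by an edge of weight $w_i/r_i$, and let $\bar g$ be the gradient of $\tilde M$ with each $\psi'(\xi_i)$ replaced by $\psi'(\bar\xi_i)$. Refresh a hinge whenever it is inserted or reported. Then $|\xi_i-\bar\xi_i|\le\delta r_i$ before every move.

If $\hat g/\hat u\le-4\delta$, make a move by adding $\delta/\hat u$ on $S$. The changes of the $\xi_i$, divided by $r_i$, have absolute sum at most $\delta$. During the move $|\xi_i-\bar\xi_i|\le2\delta r_i$, and so $|\psi'(\xi_i)-\psi'(\bar\xi_i)|\le2\delta/r_i$. Hence $\tilde M$ decreases by at least $4\delta^2-2\delta^2$.

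An alarm rings if $\bar\xi_i\ge w\theta$ at a refresh. Otherwise, throughout the next move, $\xi_i\le w\theta+2\delta(1+w\theta)\le2w\theta$. This proves the second property.

If there is no move, the minimum ratio in Theorem 4.1 is at least $-1/4$. By linear programming duality, there are numbers $\vartheta_i$ with $|\vartheta_i-\psi'(\bar\xi_i)|\le1/(4r_i)$ such that replacing every $\xi_i^+$ by $\vartheta_i\xi_i$ makes $M$ constant. If $\bar\xi_i\ge0$, then $1-\vartheta_i\in[1/(4r_i),3/(4r_i)]$, and otherwise $\vartheta_i$ lies in this range. So $0\le\vartheta_i\le1$, and the constant is at most $\min M$. Also $\xi_i^+-\vartheta_i\xi_i\le1$ at the current point, so the constant is at least $M(\Delta)-N$. □

**The model.** There is a variable $\Delta_v$ for each vertex and a variable $\Delta_h$ for each hub, all initially zero. The terminals share one variable, from which all others are measured. For a dense piece $p$ with tail $v$ and hub $h$, let $a_p=\Delta_v-\Delta_h$. For a bundle $B$ with hub $h$ and head $u$, let $b_B=\Delta_h-\Delta_u$. An edge in both $p$ and $B$ has $x_e=a_p+b_B$.

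The function $\hat H(x)=\sum_{i=1}^{2L}2^{-i}(|x|-2^{-i})^+$ is at most $H(x)$. Up to negligible error, it is at least $x^2/8$ on $[-1,1]$ and has slope $\pm1$ outside. For an edge with parameters $\ell$ and $\varphi$, let $\tau=\epsilon\ell$ and

$$Q_e(x)=C_1\epsilon\varphi\tau\hat H(x/\tau),\qquad O_e^\pm(x)=(\sigma_e^\pm-C_1\epsilon\varphi)(\pm x-\tau)^+ .$$

For a large constant $C_1$, Lemma 3.1 gives $D_e\le Q_e$ on $[-\tau,\tau]$. Comparing slopes outside this interval, we get

$$D_e\le Q_e+O_e^++O_e^-. \tag{4.1}$$

Each edge is either *explicit* or *implicit*. Initially the known edges are explicit, and an edge leaves its bundle when it becomes explicit. We write $|B|$ for the current size of a bundle and $N_B$ for its initial size. An edge may also be *calm*. Initially the calm edges are those of the firm blocks.

Let $q_B=\epsilon\Lambda|X_B|/Z$. A bundle has two sides, $+$ and $-$. The side $\pm$ is *heavy* if initially $\ell\sum_{e\in B}\sigma_e^\pm\ge q_B$, and *light* otherwise. By Lemma 3.1, every edge of $B$ satisfies

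$$\sigma_e^\pm\ell=\Omega(q_B/N_B)\text{ on a heavy side},\qquad\sigma_e^\pm\ell=O(q_B/N_B)\text{ on a light side}. \tag{4.2}$$

The edges of a bundle will be all calm or all not calm. In the second case its light sides are called *open*.

The model $M(\Delta)$ is the sum of $g\cdot\Delta$, a term $(|\Delta_i|-2Y)^+$ for every variable, and the following terms.

- An explicit edge contributes $Q_e(x_e)$. If it is calm, it has alarms on $\pm x_e$ with slope $\epsilon\varphi$ and threshold $\tau/3$. Otherwise it also contributes $O_e^+(x_e)+O_e^-(x_e)$.
- An implicit edge contributes $\frac12Q_e(2a_p)+\frac12Q_e(2b_B)$, and $\frac12O_e^\pm(2b_B)$ for each open side of its bundle.
- A dense piece has alarms on $\pm a_p$ with slope $\epsilon w_p/\ell$ and threshold $\tau/20$, until it is exposed.
- A nonempty bundle has an alarm on $\pm b_B$ with threshold $\tau/20$ for each side that is not open. The slope is $\epsilon q_B/\ell$ on a heavy side and $\epsilon\varphi|B|$ on a light side.

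All alarms have $w\theta\ge1$ by the choice of $\Lambda$. The terms of implicit edges are summed within each piece and each bundle, giving $O(L)$ hinges for each. So the initial number of hinges is $N_0=n^{3/2+o(1)}$.

To *expose* a dense piece or a bundle means to read its entries, make its implicit edges explicit, and delete its alarms. Exposure does not change which edges are calm. Figure 4.1 gives the algorithm. Its second step serves the purpose of expander pruning [19], using sampled walks in place of a flow computation.

> **Input:** The model $M$, and $L$ independent samples of the walk of each attached piece.
>
> **Output:** The vector $y'=y+\Delta$, restricted to the vertices, when there is no move and no ringing alarm.
>
> **Algorithm:** Run the procedure of Lemma 4.2. Handle ringing alarms one at a time, in a fixed order, as follows.
>
> 1. If the alarm belongs to an explicit edge, the edge stops being calm. If it belongs to a light side, all edges now in that bundle stop being calm. If it belongs to a heavy side or to a dense piece, expose that bundle or piece.
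> 2. *Release* every attached piece for which at least $L/10$ samples now contain an edge that is not calm. Expose all dense pieces anchored to it.
> 3. Expose every bundle with $|B|<N_B/2$.

Figure 4.1: Minimizing the compressed function.

The *gain* of a handled alarm is its value of $w\theta$.

**Lemma 4.3.** *Up to negligible errors, handling an alarm decreases $M(\Delta)$ by at least its gain. At all times,*

$$M(\Delta)\ge\Psi(y+\Delta)-\Psi(y)-1+\tfrac12(\|\Delta\|_\infty-2Y)^+ .$$

*Proof.* The ringing alarm has value at least $w\theta$ and is deleted. We show that the other changes do not increase $M(\Delta)$, using $x\le3\theta$ for all alarms.

When an edge stops being calm, its new terms $O_e^\pm$ are zero, because $\pm x_e\le\tau$ if it is explicit and $\pm2b_B\le\tau$ if it is implicit.

Suppose an implicit edge becomes explicit. By convexity, $Q_e(x_e)\le\frac12Q_e(2a_p)+\frac12Q_e(2b_B)$. We have $|a_p|\le3\tau/20$, so $O_e^\pm(2a_p)=0$, and on an open side $O_e^\pm(x_e)\le\frac12O_e^\pm(2b_B)$. On any other side, $\pm x_e\le6\tau/20<\tau/3$, so the new alarm or the new term $O_e^\pm$ is zero. This proves the first claim.

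For the second claim, imagine making all edges explicit, which does not increase $M(\Delta)$. Calm edges have $O_e^\pm(x_e)=0$, so (4.1) and (3.2) apply. The errors add up to a negligible multiple of $1+\|\Delta\|_\infty$. They are covered by the constant $1$ and half of the terms $(|\Delta_i|-2Y)^+$. □

Say that a walk *fails* if it contains an edge that is not calm. The calm set depends on the samples, so the next lemma needs a short argument.

**Lemma 4.4.** *With high probability, after each alarm is handled, the walk of every released piece fails with probability more than $1/20$, and the walk of every other attached piece fails with probability at most $1/5$.*

*Proof.* Fix an attached piece $p$ and all randomness except its samples. Consider the run in which $p$ is never released. This run is independent of the samples of $p$, and the failure probability of its walk starts at zero and never decreases.

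Apply the Chernoff bound at the last state where this probability is at most $1/20$, and at the first state, if any, where it exceeds $1/5$. With high probability, fewer than $L/10$ samples fail at the former and at least $L/10$ fail at the latter. The real run agrees with this run until $p$ is released. A union bound over $p$ finishes the proof. □

We will use the following fact twice. If each left node of a home graph starts a mass of walks equal to its degree, then each edge carries mass one in each step. An edge lies in at most $L$ home graphs, all from its own block. So for any nonnegative function $\gamma$ on the edges,

$$\sum_{p\text{ attached}}\mu(p)\;\mathbb E\sum_{e\in\text{walk of }p}\gamma(e)\le TL\sum_{e\text{ in firm blocks}}\varphi_e\ell_e\gamma(e). \tag{4.3}$$

**Lemma 4.5.** *If the total gain so far is $G$, then the number $N_1$ of hinge updates and entries read in handling alarms is at most $\epsilon^3G$.*

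*Proof.* Making one edge explicit takes $O(L)$ hinge updates. An alarm on a heavy side therefore costs $O(L|X_B|)$, and it gains $\epsilon^2q_B/20=\epsilon^{-4}|X_B|/20$.

A bundle exposed in step 3 has lost half of its edges through exposures of pieces. Charge $O(L|X_B|/N_B)$ to each lost edge. By (3.3), exposing a dense piece then costs $O(LZn(I))=O(L\epsilon^7w_p)$ in total. If its own alarm rang, the gain is $\epsilon^2w_p/20$.

Every other alarm costs $O(1)$ updates directly. It gains at least $\epsilon^2\varphi\ell/20\ge\epsilon^2\Lambda/(20L^3)$ for each edge that stops being calm. Apply (4.3) with $\gamma$ the indicator of these edges. By Lemma 4.4, the released pieces have total $\mu$ at most $20TL\cdot20G/\epsilon^2$. By Lemma 3.5, the dense pieces anchored to them have total weight $O(L^{13}G/\epsilon^2)$. Adding up, $N_1=O(L\epsilon^4+L^{14}\epsilon^5)G$. □

It remains to show that the model always contains a good direction. The terms $O_e^\pm$ have the exact limiting slopes and leave no slack, so the cost of the hubs must be paid by the calm edges.

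**Lemma 4.6.** *When the algorithm stops, $\min M\le-\epsilon^2\Gamma+1$.*

*Proof.* Let $y+\Delta^*$ minimize $\Psi$ with the terminals fixed. Give each left node of a home graph the value of $\Delta^*$ at its tail. For each hub $h$, fix one of its nodes $x$, and let $\Delta^*_h$ be a median of $\Delta^*$ under $\pi_x$. In this proof $x_e,a_p,b_B$ refer to $\Delta^*$. Let $\eta=\epsilon^2$. We bound $M(\eta\Delta^*)$. As $\|\Delta^*\|_\infty\le2Y$, the terms $(|\Delta_i|-2Y)^+$ vanish.

Consider an unreleased attached piece $\hat p$ with tail $v$, hub $h$ and length $\hat\ell$. By Lemmas 3.4 and 4.4, with probability at least $1/2-1/10-1/5=1/5$ its walk does not fail, and $\Delta^*_h$ lies between $\Delta_v^*$ and the value at its end. Then $|\Delta^*_v-\Delta^*_h|$ is at most the sum of $|x_e|$ along the walk. Therefore

$$H\big((\Delta^*_v-\Delta^*_h)/\hat\ell\big)\le5T^2\;\mathbb E\sum_{\text{calm }e\in\text{walk of }\hat p}H(x_e/\hat\ell).$$

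Every unexposed dense piece has an unreleased anchor. By Lemma 3.5, passing from anchors to dense pieces loses a factor $O(L^3)$ for the weights, $O(L^3)$ for their number and $O(L^2)$ for the lengths. So (4.3) and Lemma 3.1 give

$$\sum_{p\text{ unexposed}}w_pH(a_p/\ell_p)\le O(L^{27})\sum_{e\text{ calm}}D_e(x_e). \tag{4.4}$$

Next we record three bounds, for any real $x$ and $k\in\{1,2\}$. They follow from $\hat H\le H$, $C_1\epsilon\varphi\le\sigma_e^\pm/2$ and $\tau/20\ge8L\eta\ell$.

(a) $\frac1kQ_e(k\eta x)=O(\epsilon\eta)\,\varphi\ell H(x/\ell)$.

(b) An alarm of slope $w$ evaluated at $\eta x$ is at most $\eta w(x-8L\ell)^+\le\eta w\ell H(x/\ell)$.

(c) If $O_e^\pm(k\eta x)>0$, then $\frac1k(Q_e+O_e^\pm)(k\eta x)\le\sigma_e^\pm(\pm\eta x-\tau/4)\le\eta\sigma_e^\pm(\pm x-8L\ell)$.

By these bounds and Lemma 3.1, an explicit edge contributes $O(\epsilon\eta)D_e(x_e)$ if it is calm, and at most $\eta D_e(x_e)$ in any case.

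Now let $e$ be an implicit edge of $p$ and $B$, and divide the alarms of $B$ equally among its edges. Since $b_B=x_e-a_p$, Lemma 3.1 gives

$$\sigma_e^\pm(\pm b_B-8L\ell)^+\le D_e(x_e)+\sigma_e^\pm\ell H(a_p/\ell), \tag{4.5}$$

and $\varphi\ell H(b_B/\ell)=O(D_e(x_e)+\varphi\ell H(a_p/\ell))$. Let $S_e=(\epsilon\varphi\ell+q_B/N_B)H(a_p/\ell)$. The term of $e$ in $a_p$ is $O(\eta S_e)$ by (a). For its terms in $b_B$ there are two cases.

Suppose the term $O_e^\pm$ of an open side is positive. Then $e$ is not calm, and the alarm or term $O_e^\mp$ on the other side is zero. By (c), (4.5) and (4.2), the contribution is at most $\eta D_e(x_e)+O(\eta S_e)$.

Otherwise only $Q_e$ and the alarms contribute. The share of an alarm on a light side has slope $\epsilon\varphi$. Since $|B|\ge N_B/2$, the share of an alarm on a heavy side has slope at most $2\epsilon q_B/(N_B\ell)$, which is $O(\epsilon)\sigma_e^\pm$ by (4.2). By (a), (b) and (4.5), the contribution is $O(\epsilon\eta)D_e(x_e)+O(\eta S_e)$.

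By (3.3), the sum of $\epsilon\varphi\ell+q_B/N_B$ over the implicit edges of $p$ is at most $\epsilon w_p$. By (b), the alarms of $p$ contribute at most $\epsilon\eta w_pH(a_p/\ell)$. Altogether, up to negligible error,

$$M(\eta\Delta^*)\le\eta\Big(g\cdot\Delta^*+\sum_eD_e(x_e)\Big)-\frac\eta2\sum_{e\text{ calm}}D_e(x_e)+O(\epsilon\eta)\sum_{p\text{ unexposed}}w_pH(a_p/\ell_p).$$

The first term is $-\eta\Gamma$ by (3.2). The other two have nonpositive sum by (4.4), as $\epsilon=L^{-30}$. □

*Proof of Theorem 2.4.* Section 3 builds the model with $n^{o(1)}$ multiplications and $n^{3/2+o(1)}$ steps. No later part uses a multiplication.

We sample each step of a walk by trying random nodes on the other side until we find a neighbor. Consider a home graph with $n'$ left nodes. Their degrees exceed $d=n(I)/\sqrt n$, so a step from a left node takes at most $\sqrt n$ expected trials. A step from a right node $u$ takes $n'/\deg(u)$ expected trials. If one walk starts at every left node, at most $\deg(u)/d$ of them are expected at $u$ at any given time. So one step of all these walks costs at most $n'\sqrt n$ in expectation, and all sampling takes $\tilde O(n^{3/2})$ expected steps. We link each sampled edge to its walk and its bundle, so that step 2 of Figure 4.1 needs no search.

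There are at most $n^3$ hinge updates in any run, and only these can increase $\tilde M$. Let $\Xi\ge Y$ be the largest of $Y$ and the values of $\|\Delta\|_\infty$ so far. Then $M(\Delta)=O(n^3\ln\Xi)$, and Lemma 4.3 gives $\Xi=O(Y)$. Hence Lemma 4.2 applies throughout, and each hinge contributes at most $L$ to $M-\tilde M$.

Initially $\tilde M\le M(0)=0$. By Lemma 4.3, we always have $\tilde M\ge-\Gamma-1-L(N_0+N_1)$, and handling alarms has lowered $\tilde M$ by at least $G-LN_1-1$. So

$$n^{-o(1)}\cdot(\text{number of moves})+G\le\Gamma+2+LN_0+2LN_1 .$$

By Lemma 4.5, $2LN_1\le G/2$. Thus $G=O(\Gamma+LN_0)$, and the total time is $(\Gamma+N_0)n^{o(1)}$. At the end, Lemmas 4.2, 4.3, 4.5 and 4.6 give

$$\Psi(y+\Delta)-\Psi(y)\le\min M+N_0+N_1+1\le-\epsilon^2\Gamma+O(\epsilon^3\Gamma+N_0),$$

which is the required bound. □

## 5 Applications

In this section we derive Theorems 1.2 to 1.5. Each follows from a way to carry out the multiplications of Theorem 1.1 quickly.

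### 5.1 Many Flows in One Graph

Given $k=n^\kappa$ problems, run Theorem 1.1 on all of them in parallel. When every run has finished or is waiting for a multiplication, place the requested matrices side by side. All requests are then answered by $O(\log n)$ products of an $n\times n$ matrix with an $n\times k\lceil\sqrt n\rceil$ matrix. Writing $\omega'=\omega(1,1,\kappa+1/2)$, the total time is

$$\big(R\,n^{\omega'}+kn^2/R\big)n^{o(1)}.$$

Take $R=n^{(2+\kappa-\omega')/2}$, which is at most $n^{1/4}$ because $\omega'\ge\kappa+3/2$. If $R<1$, then solving the problems separately by [9] already meets the bound. This gives the first statement of Theorem 1.2.

The bound $\omega\le9/4$ of [17] was extended to rectangular products in [23, 5].

**Theorem 5.1** ([23], Corollary 1.2). *In characteristic zero, $\omega(1,1,1/2)=2$, and $\omega(1,1,x)\le1+x+1/(4x)$ for $x\ge1$.*

By convexity of the exponent, $\omega'\le2+\kappa/2$ for $\kappa\le1/2$. Substituting these bounds completes the proof of Theorem 1.2. The middle line of Table 1.1 uses instead $\omega<2.3712$ and $\omega(1,1,3/2)<2.7947$ from [4], and $\omega(1,1,5/2)<3.7205$ from [24].

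### 5.2 Flows and Connectivities Between Many Pairs

To compute the flow value from $v$ to $u$, let $c(s,v)$ and $c(u,t)$ exceed the total capacity of the graph, and set the other terminal capacities to zero. Vertex capacities are handled by splitting each vertex into an entry and an exit joined by an arc. Taking $\kappa\le1/2$, $\kappa=1$ and $\kappa=2$ in Theorem 1.2 proves Theorem 1.3.

With unit capacities we obtain edge and vertex connectivities. In particular, all pairs edge connectivities of a directed graph take $n^{3.8+o(1)}$ steps. When $m$ is polynomially larger than $n^{1.9}$, this is less than the $\tilde O(m^2)$ bound of [10] for updating them after one edge changes.

### 5.3 Translation Invariant Graphs

Suppose $V$ is a box in $\mathbb Z^d$ and $c(v,u)$ depends only on $u-v$. This describes, for example, the binary labeling of an image in which every pair of pixels pays a penalty for disagreeing that depends on their offset. The input has size $O(n)$, but the graph may have $\Omega(n^2)$ arcs, and applying [9] to it takes $n^{2+o(1)}$ steps.

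Each $A_i(v,u)$ also depends only on $u-v$. So a product of $A_i$ or $A_i^T$ with a vector is an integer convolution, and a multiplication takes $\tilde O(n^{3/2})$ steps by the fast Fourier transform. Theorem 1.1 with $R=n^{1/4}$ proves Theorem 1.4.

### 5.4 Ranks of Generic Matrices

The rank $r$ of a generic matrix can be computed by substituting random values and applying [10], which takes $\tilde O(n^2+r^\omega)$ steps for a dense pattern. The substitution destroys any structure that would allow fast products. We multiply by the pattern itself.

Form a graph on $2n$ vertices, with a unit capacity arc from row $i$ to column $j$ whenever entry $(i,j)$ is nonzero. For a given submatrix, join $s$ to its rows and its columns to $t$ with capacity one. The maximum flow value is the size of a maximum matching between these rows and columns, which is the rank of the submatrix. Only the terminal capacities depend on the submatrix, so Theorem 1.2 applies. If the pattern is Toeplitz, the multiplications are convolutions as in Section 5.3. This proves Theorem 1.5.
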